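# Holomorphic maps driven by an expanding map and the generic dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study skew products $(x,z)\mapsto(bx,f_x(z))$ whose fibre maps are rational and expand less than the base. These systems are deterministic, so there is no noise that one could enlarge. We show that noise-induced order is nevertheless generic in every $C^r$ topology. A generic system is either regular or chaotic. In the regular case the fibre Lyapunov exponent is negative for every initial value and almost every base point. For polynomial fibres only this case occurs. Moreover, the exceptional set has infinite codimension: after almost every small smooth perturbation of a finite-dimensional family, every member of the family satisfies the dichotomy.

## 1 Introduction

### 1.1 Background

A rational map is chaotic on its Julia set, but a random composition of rational maps is often stable near every given point. Fornæss and Sibony [FS] found this for small random perturbations of one map, and Sumi [Su] proved it for generic i.i.d. polynomial systems. Sumi and Watanabe [SW] treated Markov rules. They showed that mean stable or chaotic systems are dense. They also showed that, in suitable families, almost every parameter is mean stable for all but countably many noise sizes. They compare these results with the density of hyperbolicity and with Lyubich's theorem on real quadratic maps [Ly].

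The density proofs in [Su, SW] enlarge the support of the noise, so that the possible images of a point fill an open set. As a field of application, [SW] proposes skew products over base maps with Markov partitions. There this method is not available. However we perturb the system, a point of the base has finitely many preimages, and the same perturbation acts at every return to a given place.

For real fibres the expected conclusion is in fact false. Viana [Vi] constructed an open set of real quadratic skew products with positive fibre exponent; see also [HS]. For partially hyperbolic surface endomorphisms, Tsujii [Ts] proved generic finiteness of physical measures without excluding zero exponents. Much more is known when contraction or expansion on average is assumed [BV, Do, An, BM, AB, Co].

In this paper we prove the sign of the exponent for holomorphic fibres, without assuming anything about the hyperbolicity of individual fibre maps. The main difficulty is to exclude the exponent zero.

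### 1.2 Definitions

Fix integers $b,d\ge2$. Let $\mathbb T=\mathbb R/\mathbb Z$ and $Tx=bx$, and let $\mathrm{Leb}$ be Lebesgue measure on $\mathbb T$. Distances, discs and norms of derivatives on $\widehat{\mathbb C}$ are spherical. We treat two cases together.

- **Rational case.** $\mathcal X$ is the space of rational maps of degree $d$. We set $q=3$, and $A_\tau$ is the rotation $\exp\tau$ of the sphere, for $\tau\in\mathbb R^3\cong\mathfrak{so}(3)$.
- **Polynomial case.** $\mathcal X$ is the space of polynomials of degree $d$, or the family $\{z^d+c\}$. We set $q=2$ and $A_\tau(z)=z+\tau$, for $\tau\in\mathbb R^2\cong\mathbb C$.

**Definition 1.1.** A *driven system* is a Lipschitz map $f\colon\mathbb T\to\mathcal X$, $x\mapsto f_x$. We write
$$F(x,z)=(Tx,f_x(z)),\qquad f^n_x=f_{T^{n-1}x}\circ\dots\circ f_x .$$
The *Julia set* $J_x$ consists of the points near which $\{f^n_x\}_n$ is not equicontinuous. We call $f$ *dominated* if $L:=\sup_{x,z}\|Df_x(z)\|<b$.

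Let $f$ be dominated, and let $\Gamma_K$ be the compact space of $K$-Lipschitz curves $\gamma\colon[0,1]\to\widehat{\mathbb C}$. For $j=0,\dots,b-1$ put
$$h_j(y)=(y+j)/b,\qquad \Phi_j\gamma(y)=f_{h_j(y)}\big(\gamma(h_j(y))\big).$$
If $x\mapsto f_x(z)$ is $L_1$-Lipschitz for every $z$, then $\Phi_j\Gamma_K\subset\Gamma_{(LK+L_1)/b}$. Hence $\Gamma_K$ is invariant for $K\ge K_0:=L_1/(b-L)$.

**Definition 1.2.** A probability measure $\nu$ on $\Gamma_K$ is *stationary* if $\nu=b^{-1}\sum_j(\Phi_j)_*\nu$. It is then carried by $\Gamma_{K_0}$. The image $\mu_\nu$ of $\nu\otimes\mathrm{Leb}$ under $(\gamma,x)\mapsto(x,\gamma(x))$ is $F$-invariant, and is called a *Gibbs u-state*. Its *exponent* is
$$\chi(\mu_\nu)=\int\log\|Df_x(z)\|\,d\mu_\nu\in[-\infty,\infty).$$

**Definition 1.3.** A dominated system is *regular* if every Gibbs u-state has negative exponent. It is *chaotic* if every Gibbs u-state has non-negative exponent and has support $\mathbb T\times\widehat{\mathbb C}$.

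We next define the measure on perturbations to which "almost every" refers.

**Definition 1.4.** Fix integers $r\ge1$ and $k_0\ge2$. Fix a smooth function $\psi\colon\mathbb R\to[0,1]$ that equals $1$ on $[0,1]$ and is supported in $(-1,2)$. For $k\ge k_0$ and $0\le u<b^k$, regard $\psi_{k,u}(x)=\psi(b^kx-u)$ as a function on $\mathbb T$.

Let $\xi_{k,u}\in\mathbb R^q$ be independent random vectors with the following law. With probability $1-b^{-k/10}$ we have $\xi_{k,u}=0$. Otherwise $\xi_{k,u}$ is distributed on the ball $|\xi|\le b^{-(r+1)k}$, with density proportional to $|\xi|^{-q}(\log|\xi|)^{-2}$. Set
$$t_k=\sum_u\xi_{k,u}\psi_{k,u},\qquad t=\sum_{k\ge k_0}t_k,\qquad f^t_x=A_{t(x)}\circ f_x .$$

We always have $|t|\le1/4$ and $\|t\|_{C^r}=O(b^{-k_0})$. The law of $t$ has compact support in $C^r$, and it does not depend on $f$.

### 1.3 Main Results

We first describe the two kinds of systems. This part follows the known theory of mostly contracting systems [BV, Do, An, BM], and we include a short proof.

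**Main Result 1 (Theorem 2.4).** *If $f$ is regular, there exist $\alpha<0$ and $s>0$ such that the following hold.*

1. *For every Lipschitz curve $\gamma$, in particular for every constant one, and for almost every $x$,*
$$\limsup_{n\to\infty}\tfrac1n\log\|Df^n_x(\gamma(x))\|\le\alpha .$$
*Moreover, some disc $B$ about $\gamma(x)$ satisfies $\operatorname{diam}f^n_x(B)=O(e^{\alpha n})$.*
2. *For almost every $x$, the set $J_x$ has upper box dimension at most $2-s$, and hence zero area.*
3. *There are finitely many ergodic Gibbs u-states $\mu_1,\dots,\mu_m$. Let $P_i(z)$ be the measure of the set of $x$ for which the orbit of $(x,z)$ equidistributes to $\mu_i$. Then $P_i$ is $s$-Hölder continuous on $\widehat{\mathbb C}$, and $\sum_iP_i\equiv1$.*

*If $f$ is chaotic, then for every Lipschitz curve $\gamma$ and almost every $x$, the orbit of $(x,\gamma(x))$ is dense in $\mathbb T\times\widehat{\mathbb C}$.*

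The next result is the generic dichotomy.

**Main Result 2 (Theorem 5.2).** *Let $1\le r\le\infty$. In the space of dominated $C^r$ systems, the regular systems form an open set. In the polynomial case this set is dense. In the rational case the systems that are regular or chaotic form a residual set.*

It follows from our principal result, which concerns families.

**Main Result 3 (Theorem 5.1).** *Let $\Lambda$ be a compact subset of a Euclidean space, and let $(\lambda,x)\mapsto f^\lambda_x\in\mathcal X$ be Lipschitz on $\Lambda\times\mathbb T$. Fix $r$ and $k_0$. For almost every $t$, the following holds for **every** $\lambda\in\Lambda$. If $f^{\lambda,t}:=(f^\lambda)^t$ is dominated, then it is regular or chaotic. In the polynomial case it is regular.*

Thus the exceptional parameters of a typical family form the empty set, and not merely a null set. This is the sense in which the exceptional systems have infinite codimension. Taking $\Lambda$ to be a point, we see that they are shy in the sense of [HSY] in the space $C^r(\mathbb T,\mathbb C)$ of systems $z^d+c(x)$.

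If $|c|\le2$, the spherical derivative of $z^2+c$ is less than $10$. We therefore obtain a deterministic counterpart of the quadratic example in [SW].

**Corollary 1.5.** *Let $b\ge10$. For almost every $t$, the system*
$$(x,z)\mapsto\big(bx,\ z^2+c+a\,e^{2\pi ix}+a'e^{-2\pi ix}+t(x)\big)$$
*is regular for all $c,a,a'\in\mathbb C$ with $|c|+|a|+|a'|\le7/4$.*

Some perturbation is necessary. Viana's maps, extended to complex $z$, are dominated polynomial systems, and by Main Result 1 they are not regular.

**Remark 1.6.** Regularity is weaker than the mean stability of [SW], which requires uniform contraction on a trapping region. We do not prove that uniform contraction is dense. We also do not treat non-dominated systems or non-linear base maps.

### 1.4 Structure of the paper

In Section 2 we collect the properties of Gibbs u-states and prove Main Result 1.

Section 3 contains the main construction. We show that, for almost every perturbation, a typical non-contracting orbit segment can be exchanged for another one that ends near any prescribed nearby point. The idea that a non-contracting centre forces the unstable curves to spread out is due to Tsujii [Ts]. He controls the angles between curves, and notes that interference prevents control of their positions. Our perturbations are sparse, which removes this interference. The use of a random perturbation with a very small probability of failure goes back to Moreira and Yoccoz [MY].

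In Section 4 we make such exchanges at all scales, by a backward covering argument of the kind used for blenders [BD]. This produces open sets in the support of every ergodic Gibbs u-state with non-negative exponent. The Schwarz lemma then gives the dichotomy. In Section 5 we deduce Main Results 2 and 3.

## 2 Gibbs u-states and regular systems

Let $f$ be dominated. Fix $K\ge K_0$ and write $\Gamma=\Gamma_K$. For a word $w=j_1\cdots j_n$ put
$$h_w=h_{j_1}\circ\dots\circ h_{j_n},\qquad I_w=h_w([0,1)),\qquad\Phi_w=\Phi_{j_n}\circ\dots\circ\Phi_{j_1}.$$
Then $\Phi_w\gamma(y)=f^n_{h_w(y)}(\gamma(h_w(y)))$.

Define $\hat F(\gamma,x)=(\Phi_{\lfloor bx\rfloor}\gamma,Tx)$ on $\Gamma\times[0,1)$. The map $(\gamma,x)\mapsto(x,\gamma(x))$ semiconjugates $\hat F$ to $F$. The digits of $x$ are independent, so $\hat F$ is the skew product of an i.i.d. random walk on $\Gamma$. We use the following standard facts [Ki, Chapter I].

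- The stationary measures form a non-empty compact convex set.
- Its extreme points are the $\nu$ for which $\nu\otimes\mathrm{Leb}$ is ergodic. We call these *ergodic*. Every stationary measure is an average of ergodic ones.
- Every non-empty closed set invariant under all $\Phi_j$ carries an ergodic stationary measure.

In particular, the ergodic Gibbs u-states are the measures $\mu_\nu$ with $\nu$ ergodic.

Let $\mu=\mu_\nu$ and $y\in[0,1]$. Let $\mu_y$ be the law of $\gamma(y)$ under $\nu$, and set
$$S_y=\operatorname{supp}\mu_y=\{\gamma(y):\gamma\in\operatorname{supp}\nu\}.$$
The set $S_y$ is $K$-Lipschitz in $y$ for the Hausdorff metric, and
$$\mu_y=\frac1b\sum_j(f_{h_j(y)})_*\mu_{h_j(y)},\qquad f_{h_j(y)}(S_{h_j(y)})\subset S_y.\tag{2.1}$$
The measure $\mu$ has full support if and only if $S_y=\widehat{\mathbb C}$ for all $y$. The *basin* $\mathcal B(\mu)$ is the set of points whose orbits equidistribute to $\mu$.

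For $\delta>0$ let $\varphi(x,z)=\log(\|Df_x(z)\|+\delta)$. This function is Lipschitz, and it decreases to $\log\|Df_x(z)\|$ as $\delta\downarrow0$. For $\alpha<0$ put
$$\varphi_n=\sum_{i<n}\varphi\circ F^i,\qquad\Omega=\sup_{n\ge0}e^{\varphi_n-n\alpha}.$$

**Lemma 2.1.** *There is $\rho_0>0$ with the following property. If $\Omega(x,z)<\infty$, then $f^n_x$ is $\Omega(x,z)e^{n\alpha}$-Lipschitz on $B=B(z,\rho_0/\Omega(x,z))$ for every $n$. Hence $B\cap J_x=\emptyset$, and a basin that contains one point of $\{x\}\times B$ contains all of them.*

*Proof.* Choose $\rho_0$ so that $f_x$ is $e^{\varphi(x,z)}$-Lipschitz on $B(z,\rho_0)$ for all $(x,z)$. By induction, $f^n_x$ is $e^{\varphi_n(x,z)}$-Lipschitz on $B$ and maps $B$ into $B(f^n_x(z),\rho_0)$. ∎

**Lemma 2.2.** *Let $\mathcal E\subset\Gamma\times[0,1)$ be a Borel set with $\hat F^{-1}\mathcal E\subset\mathcal E$, and let $\Psi(\gamma)=\mathrm{Leb}\{x:(\gamma,x)\in\mathcal E\}$. Suppose that for every $\gamma$ there is a word $w$ such that $\Psi$ has a positive lower bound near $\Phi_w\gamma$. Then $\Psi\equiv1$.*

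*Proof.* The set $\{x:(\gamma,x)\in\mathcal E\}$ has density at least $\Psi(\Phi_w\gamma)$ in $I_w$. In particular $\Psi\ge b^{-|w|}\Psi\circ\Phi_w$, and compactness gives $\inf\Psi>0$. So the density is bounded below in every $I_w$. The Lebesgue density theorem completes the proof. ∎

**Lemma 2.3.** *Suppose that an ergodic Gibbs u-state $\mu$ has full support and $\chi(\mu)\ge0$. Then no ergodic Gibbs u-state has negative exponent.*

*Proof.* Suppose that $\mu'$ is ergodic and $\chi(\mu')<0$. Choose $\delta$ and $\alpha$ with $\int\varphi\,d\mu'<\alpha<0$. By the ergodic theorem, $\mu'$-almost every point lies in $\mathcal B(\mu')$ and satisfies $\Omega<\infty$. By Lemma 2.1, $\mathcal B(\mu')$ contains a disc in almost every fibre. Every $\mu_x$ has full support, so $\mu(\mathcal B(\mu'))>0$. Hence $\mu=\mu'$, a contradiction. ∎

**Theorem 2.4.** *Main Result 1 holds.*

*Proof.* Let $f$ be regular. The compact sets $\{\nu:\int\varphi\,d\mu_\nu\ge0\}$ decrease to the empty set as $\delta\downarrow0$. So we can fix $\delta>0$ and $\alpha<0$ with $\int\varphi\,d\mu\le4\alpha$ for all Gibbs u-states.

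Every limit of Cesàro averages of the walk is stationary, even if the initial curve varies. Therefore, for all large $n$ and all $\gamma\in\Gamma$,
$$\int\varphi_n(x,\gamma(x))\,dx\le3n\alpha.$$
If $|w|=n$, the oscillation of $\varphi_n(x,\gamma(x))$ on $I_w$ is bounded independently of $n$, $w$ and $\gamma$. Indeed, its $i$-th term has oscillation $O(b^{i-n})$. Fix a large $n$, and put
$$\sigma(\gamma,w)=\sup_{x\in I_w}\big(\varphi_n(x,\gamma(x))-n\alpha\big).$$
This function is bounded, and its mean over $w$ is at most $n\alpha<0$. Hence, for small $s>0$, the mean of $e^{s\sigma}$ over $w$ is at most a constant $\vartheta<1$, uniformly in $\gamma$. Multiplying over consecutive blocks of $n$ digits gives $\int e^{s(\varphi_{jn}-jn\alpha)}dx\le\vartheta^j$ along every curve in $\Gamma$. Summing over $j$, we obtain
$$\sup_{\gamma\in\Gamma}\int\Omega(x,\gamma(x))^s\,dx<\infty.\tag{2.2}$$

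The number $\alpha$ does not depend on $K$. So (1) follows from (2.2) and Lemma 2.1.

Now apply (2.2) to constant curves. By Fubini's theorem, $\Omega(x,\cdot)^s$ is integrable on the sphere for almost every $x$. Since $\operatorname{dist}(z,J_x)\ge\rho_0/\Omega(x,z)$, the $\varepsilon$-neighbourhood of $J_x$ has area $O(\varepsilon^s)$. This proves (2).

For each ergodic $\nu$, choose $\gamma_\nu\in\operatorname{supp}\nu$ with $(x,\gamma_\nu(x))\in\mathcal B(\mu_\nu)$ for almost every $x$. By (2.2) there is $\rho_1>0$, independent of $\nu$, such that
$$\{x\}\times B(\gamma_\nu(x),\rho_1)\subset\mathcal B(\mu_\nu)$$
for a set of $x$ of measure at least $1/2$. Distinct basins are disjoint, so there are finitely many ergodic Gibbs u-states.

The closure of the orbit $\{\Phi_w\gamma\}_w$ of any curve carries an ergodic $\nu$, and so contains some $\gamma_\nu$. Apply Lemma 2.2 to the preimage of the union of the basins. This gives $\sum_iP_i\equiv1$. Finally,
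$$|P_i(z)-P_i(z')|\le\mathrm{Leb}\{x:\Omega(x,z)\ge\rho_0/\operatorname{dist}(z,z')\}=O(\operatorname{dist}(z,z')^s).$$
This proves (3).

Let $f$ be chaotic, and let $O\subset\mathbb T\times\widehat{\mathbb C}$ be open and non-empty. The orbit closure of any curve carries a stationary measure, whose Gibbs u-state has full support. So the graph of some $\Phi_w\gamma$ meets $O$. Apply Lemma 2.2 to the set of $(\gamma,x)$ for which the orbit of $(x,\gamma(x))$ enters $O$, and let $O$ run through a countable base. ∎

## 3 Flexible orbit segments

Fix $r$, $k_0$ and a family $(f^\lambda)_{\lambda\in\Lambda}$ as in Main Result 3. The maps $A_\tau\circ f^\lambda_x$ with $|\tau|\le1$ form a compact set $\mathcal Y\subset\mathcal X$. In the polynomial case, we fix a neighbourhood $\mathcal N$ of $\infty$ such that
$$g(\mathcal N)\subset\mathcal N\quad\text{and}\quad\|Dg\|\le1/b\ \text{ on }\mathcal N,\qquad\text{for all }g\in\mathcal Y.\tag{3.1}$$

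A *segment* of length $\ell$ consists of maps $g_0,\dots,g_{\ell-1}\in\mathcal Y$ and points $z_0,\dots,z_\ell$ with $z_{i+1}=g_i(z_i)$. We write
$$D_{i,j}=\prod_{i\le s<j}\|Dg_s(z_s)\|,$$
and call $D_{0,\ell}$ the *total derivative*. Two segments are *$\varepsilon$-close* if corresponding points and corresponding maps are within $\varepsilon$ of each other.

**Lemma 3.1.** *There is $c_0>0$ with the following property. Suppose that a segment satisfies*
$$\rho\sum_{i<\ell}(D_{i,i+1}D_{i,\ell})^{-1}\le c_0.$$
*Then $g_{\ell-1}\circ\dots\circ g_i$ has an inverse branch $\phi_i$ on $B(z_\ell,\rho)$ with $\phi_i(z_\ell)=z_i$. For every disc $B(\zeta,\varepsilon)\subset B(z_\ell,\rho)$,*
$$B\big(\phi_i(\zeta),\varepsilon/(2D_{i,\ell})\big)\subset\phi_i(B(\zeta,\varepsilon))\subset B\big(\phi_i(\zeta),2\varepsilon/D_{i,\ell}\big).$$

*Proof.* Second derivatives are bounded on $\mathcal Y$. So there are $c_1,C_1>0$ with the following property. If $g\in\mathcal Y$ and $a=\|Dg(z)\|>0$, then $g$ is injective on $B(z,c_1a)$, and the image of this disc contains $B(g(z),c_1a^2/2)$. Moreover, on this disc,
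$$\big|\log(\|Dg(z')\|/a)\big|\le C_1\operatorname{dist}(z,z')/a\le\log2.$$

We show by downward induction that $\phi_i$ exists and that $\frac12\le D_{i,\ell}\|D\phi_i\|\le2$. Let $a=D_{i,i+1}$. The image of $\phi_{i+1}$ lies within $2\rho/D_{i+1,\ell}\le2c_0a^2$ of $z_{i+1}$. So $\phi_i$ exists if $c_0$ is small, and its image lies within $4\rho/D_{i,\ell}$ of $z_i$. This step adds at most $4C_1\rho/(aD_{i,\ell})$ to the logarithmic distortion. The total is at most $4C_1c_0$, which is less than $\log2$ for small $c_0$. The inclusions follow from the bounds on $D\phi_i$ and from the injectivity of $\phi_i$. ∎

**Notation.** Let $M=4r+12$, and let $H\ge2M$ be an integer. At *level* $k$ we put
$$\theta=b^{-k/200},\qquad R=b^{-(r+2)k},\qquad\ell=Hk,\qquad N=(H-M)k.$$
Thus $\xi_{k,u}\ne0$ has probability $\theta^{20}$, and $R\le\theta^{600}$. The positive constants $c$ and $C$ below may depend on $H$, but not on $k$. All estimates are for large $k$.

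A segment of length $\ell$ is *$a$-good* if $D_{i,j}\ge a\theta$ for all $i<j$. We use this only for $\frac1{16}\le a\le1$. Lemma 3.1 applies to a good segment with $\rho=\theta^3$.

**Lemma 3.2.** *Suppose that two segments of length $\ell$ are $\theta^2$-close and that one of them is $\frac1{16}$-good. Then their numbers $D_{i,j}$ agree up to a factor $2$.*

*Proof.* Corresponding factors have ratio $1+O(\theta)$, and $\ell\theta\to0$. ∎

Let $f=f^{\lambda,t}$ be dominated, and let $\Gamma=\Gamma_K$ be as in Section 2. Let $\gamma\in\Gamma$, $|w|=\ell$ and $y\in[0,1]$. We denote by $[\gamma,w,y]$ the segment given by $\ell$ iterations of $F$ from $(h_w(y),\gamma(h_w(y)))$. It ends at $\Phi_w\gamma(y)$.

**Definition 3.3.** The segment $[\gamma,w,y]$ is *flexible* if for every $\zeta\in B(\Phi_w\gamma(y),R)$ there is a word $w'$ of length $\ell$ such that:

1. $w'$ and $w$ have the same first $N$ digits;
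2. $\operatorname{dist}(\Phi_{w'}\gamma(y),\zeta)\le\theta^4R$;
3. $[\gamma,w',y]$ is $\frac18$-good, and its total derivative is at most $24$ times that of $[\gamma,w,y]$.

For $x\in I_w$, we call $(\gamma,x)$ *exceptional at level $k$* if $[\gamma,w,T^\ell x]$ is $1$-good but not flexible. The system $f$ is *flexible* if there is $H\ge 2M$ such that, for all large $k$ and all $\gamma\in\Gamma$,
$$\mathrm{Leb}\{x:(\gamma,x)\text{ is exceptional at level }k\}\le\theta^9.$$

The following is the key proposition.

**Proposition 3.4.** *For almost every $t$, every dominated member of the family $(f^{\lambda,t})_{\lambda\in\Lambda}$ is flexible.*

*Proof.* In Steps 1–4 we fix $H\ge2M$ and prove statements that hold almost surely for all large $k$. There are countably many $H$, so these statements hold almost surely for all $H$ at once. In Step 5 we choose $H$ according to the system.

**Step 1: few orbits meet the perturbation of level $k$.** Let $m(x)$ be the number of pairs $(i,u)$ such that
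$$0\le i<\ell,\qquad T^ix\in\operatorname{supp}\psi_{k,u},\qquad\xi_{k,u}\ne0.$$
For a given $x$, at most $3\ell$ pairs satisfy the first two conditions. Hence $\mathbb P(m(x)\ge1)\le3\ell\theta^{20}$. If no $u$ occurs in two of these pairs, then also $\mathbb P(m(x)\ge2)\le(3\ell\theta^{20})^2$.

If some $u$ does occur twice, then $T^ix$ and $T^{i'}x$ are within $3b^{-k}$ of each other for some $i<i'<\ell$. The set of such $x$ has measure at most $3\ell^2b^{-k}$, because multiplication by $b^{i'}-b^i$ preserves $\mathrm{Leb}$. By Fubini's theorem, Markov's inequality and the Borel–Cantelli lemma, almost surely for all large $k$,
$$\mathrm{Leb}\{m\ge1\}\le\theta^{19},\qquad\mathrm{Leb}\{m\ge2\}\le\theta^{39}.\tag{3.2}$$

**Step 2: classes of orbits.** We condition on all levels other than $k$, and write $\tau=t-t_k$. Choose $b^{-2\ell}$-dense sets $\Lambda_k\subset\Lambda$ and $Z_k\subset\widehat{\mathbb C}$, each with at most $e^{Ck}$ points. Choose also an $R$-dense set $Y_k\subset\widehat{\mathbb C}$ with at most $CR^{-2}$ points.

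Fix $y\in[0,1)$, a word $v$ of length $N$, a parameter $\lambda_0\in\Lambda_k$ and a point $z\in Z_k$. Let
$$W=W(v,y)=\{x\in I_v:T^\ell x=y\}.$$
A point $x\in W$ is specified by its next $Mk$ digits after $v$. We divide them into $M$ blocks of length $k$, and read the blocks as integers $u_1(x),\dots,u_M(x)\in[0,b^k)$. With $i_j=N+(j-1)k$ we have
$$\psi_{k,u_j(x)}(T^{i_j}x)=1.\tag{3.3}$$

The *background segment* of $x\in W$ is the segment of length $\ell$ of the system $f^{\lambda_0,\tau}$ starting at $(x,z)$. It does not depend on $t_k$. We sort the points whose background segment is $\frac12$-good into *classes*, according to two labels:

- the point of $Y_k$ nearest to the endpoint, with ties broken by a fixed rule, which we call the *centre* of the class;
- the integer part of $\log D_{0,\ell}$.

There are at most $CkR^{-2}$ classes.

Let $\mathcal C$ be a class. Call $u$ *heavy at position $j$* if more than $b^{-k/2}|\mathcal C|$ points of $\mathcal C$ have $u_j=u$. Otherwise call it *light at position $j$*. At each position there are at most $b^{k/2}$ heavy values. So at most $b^{Mk/2}$ points of $\mathcal C$ have all their blocks heavy.

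Call $\mathcal C$ *rich* if $|\mathcal C|\ge2b^{Mk/2}$. The classes that are not rich together occupy a proportion at most
$$CkR^{-2}b^{-Mk/2}=Ckb^{-2k}\tag{3.4}$$
of $W$. In a rich class, at least half of the points have a light block. We can therefore fix a position $j$ such that
$$\mathcal C'=\{x\in\mathcal C:u_j(x)\text{ is light at position }j\}\quad\text{satisfies}\quad|\mathcal C'|\ge|\mathcal C|/(2M).$$

**Step 3: one kick can reach a given target.** Let $\mathcal C$ be rich. Let $\zeta\in Z_k$ lie within $4R$ of its centre, let $x\in\mathcal C'$, and put $i=i_j$.

For $\xi\in\mathbb R^q$, the *kicked segment* is obtained from the background segment of $x$ by replacing $\tau(T^ix)$ with $\tau(T^ix)+\xi$ in the map $g_i$. The initial point and all other maps are kept. Let $E(x,\zeta)$ be the set of $\xi\ne0$ for which the kicked segment is $\theta^2$-close to the background segment and ends within $\theta^4R/2$ of $\zeta$. We claim that, for every $u$,
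$$\mathbb P(\xi_{k,u}\in E(x,\zeta))\ge\beta:=\theta^{29}.\tag{3.5}$$

Put $\sigma=R/D_{i+1,\ell}$, computed along the background segment. Then $e^{-Ck}\le\sigma\le2R/\theta$. The point $\zeta$ is within $5R$ of the endpoint $z_\ell$. By Lemma 3.1, $\phi_{i+1}(B(\zeta,\theta^4R/2))$ contains a disc $B'$ of radius $\theta^4\sigma/4$ with $B'\subset B(z_{i+1},11\sigma)$. An orbit that is in $B'$ at time $i+1$ stays within $CR/\theta$ of the background orbit from then on.

Write $z_{i+1}=A_{\tau(T^ix)}(z')$. The map $\xi\mapsto A_{\tau(T^ix)+\xi}(z')$ is a submersion at $0$, with uniform bounds. In the rational case this is clear. In the polynomial case it suffices to know that $z_{i+1}\notin\mathcal N$. This holds because otherwise (3.1) would give $D_{i+1,\ell}\le b^{-(k-1)}<\theta/2$.

Consequently, the vectors $\xi$ with $|\xi|\le C\sigma$ that send $z'$ into $B'$ form a set of volume at least $c\theta^8\sigma^q$. All of them except possibly $0$ belong to $E(x,\zeta)$. We have $C\sigma\le b^{-(r+1)k}$. On the ball of radius $C\sigma$, the law of $\xi_{k,u}$ therefore has density at least $c\theta^{20}\sigma^{-q}k^{-2}$. The probability in (3.5) is thus at least $c\theta^{28}k^{-2}\ge\beta$.

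**Step 4: many kicks do reach the target.** Set
$$Q(\mathcal C,\zeta)=|\mathcal C|^{-1}\,\#\{x\in\mathcal C':\xi_{k,u_j(x)}\in E(x,\zeta)\}.$$
The sets $\mathcal C'$ and $E(x,\zeta)$ do not depend on $t_k$. Grouping the points according to $u_j(x)$, we write $Q$ as a sum of independent random variables. Each takes values in $[0,b^{-k/2}]$, because the values of $u_j$ are light. By (3.5), $\mathbb EQ\ge\beta/(2M)$. The Chernoff bound gives
$$\mathbb P\Big(Q\le\frac\beta{4M}\Big)\le\exp\Big(-\frac{\beta b^{k/2}}{16M}\Big)=\exp\Big(-\frac{\theta^{-71}}{16M}\Big).$$

Call $y$ *lucky* if $Q(\mathcal C,\zeta)>\beta/(4M)$ for all choices of $v$, $\lambda_0$, $z$, rich $\mathcal C$ and $\zeta$ as above. There are at most $e^{Ck}$ choices, and the bound above is doubly exponentially small. As in Step 1, almost surely for all large $k$,
$$\mathrm{Leb}\{y:y\text{ is not lucky}\}\le b^{-k}.\tag{3.6}$$

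**Step 5: conclusion.** Fix $t$ for which (3.2) and (3.6) hold for every $H$ and all large $k$. Let $f^{\lambda,t}$ be dominated, with constants $L<b$ and $K$. Note that $L\ge1$. Choose $H\ge2M$ with
$$(L/b)^Hb^M\le b^{-3(r+2)}.$$

Let $\gamma\in\Gamma$. Choose $\lambda_0\in\Lambda_k$ nearest to $\lambda$. For each word $v$ of length $N$, choose $z_v\in Z_k$ nearest to $\gamma(h_v(0))$. To $x\in I_v$ we attach two more segments of length $\ell$:

- the *true segment*, of the system $f^{\lambda,t}$, starting at $(x,\gamma(x))$;
- the *model segment*, of the system $f^{\lambda_0,t}$, starting at $(x,z_v)$.

Their points stay within $L^\ell(Kb^{-N}+C\ell b^{-2\ell})\le R^2$ of each other. So the two segments are $R^2$-close.

We use the classes of $W(v,y)$ defined by $\lambda_0$ and $z_v$. Call a class *spoiled* if the proportion of its points with $m\ge2$ exceeds $\beta/(4M)$. The spoiled classes in $W(v,y)$ contain at most
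$$(4M/\beta)\,\#\{x\in W(v,y):m(x)\ge2\}$$
points. Let $X$ be the set of $x$ for which at least one of the following holds:

- $m(x)\ge1$;
- $T^\ell x$ is not lucky;
- $x$ belongs to a class that is spoiled or not rich.

Lebesgue measure is the average over $v$ and $y$ of the uniform measures on the sets $W(v,y)$. By (3.2), (3.4) and (3.6),
$$\mathrm{Leb}(X)\le\theta^{19}+b^{-k}+Ckb^{-2k}+4M\theta^{39}/\beta\le\theta^9.$$

It remains to show that the true segment of $x\notin X$ is flexible if it is $1$-good. Since $m(x)=0$, the model segment of $x$ is its background segment. By Lemma 3.2 it is $\frac12$-good. So $x$ belongs to a class $\mathcal C$, which is rich and not spoiled.

Let $\zeta$ be within $R$ of the true endpoint, and choose $\zeta_0\in Z_k$ nearest to $\zeta$. Then $\zeta_0$ is within $4R$ of the centre of $\mathcal C$. Since $T^\ell x$ is lucky and $\mathcal C$ is not spoiled, there is $x'\in\mathcal C'$ with
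$$\xi_{k,u_j(x')}\in E(x',\zeta_0)\quad\text{and}\quad m(x')\le1.$$
The pair $(i_j,u_j(x'))$ is counted in $m(x')$, so it is the only one. By (3.3), the model segment of $x'$ is exactly the kicked segment with $\xi=\xi_{k,u_j(x')}$.

Let $w'$ be the word formed by the first $\ell$ digits of $x'$. It begins with $v$. The true segment of $x'$ ends within $\theta^4R/2+R^2+b^{-2\ell}\le\theta^4R$ of $\zeta$. Two applications of Lemma 3.2 show that it is $\frac18$-good.

Finally, the background segments of $x$ and $x'$ have total derivatives within a factor $e<3$ of each other. Together with the three applications of Lemma 3.2, this gives the factor $24$ in Definition 3.3. ∎

## 4 The dichotomy of flexible systems

In this section $f=f^{\lambda,t}$ is flexible, and $\nu$ is an ergodic stationary measure. We assume that $\mu=\mu_\nu$ has exponent $\chi\ge0$. Then $\log\|Df_x(z)\|$ is $\mu$-integrable.

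We work in the natural extension of $(\hat F,\nu\otimes\mathrm{Leb})$. Its points are backward orbits $(\gamma_{-s},x_{-s})_{s\ge0}$, and almost surely $\gamma_{-s}\in\operatorname{supp}\nu$ for all $s$. Put
$$z_{-s}=\gamma_{-s}(x_{-s}),\qquad\Delta_s=\|Df^s_{x_{-s}}(z_{-s})\|.$$
The ergodic theorem gives, almost surely,
$$\log\Delta_s=\chi s+o(s).\tag{4.1}$$

**Lemma 4.1.** *Fix a strictly increasing sequence of levels $k_i$, and times $s_i=O(k_i)$. Almost surely, for all large $i$, the segment from time $-s_i-Hk_i$ to time $-s_i$ is $1$-good and flexible at level $k_i$.*

*Proof.* By (4.1), all the numbers $D_{j,j'}$ of this segment are at least $e^{-o(k_i)}$. So it is $1$-good for large $i$. Its initial point has law $\nu\otimes\mathrm{Leb}$, and is therefore exceptional with probability at most $b^{-9k_i/200}$. Now apply the Borel–Cantelli lemma. ∎

**Proposition 4.2.** *For $\mu$-almost every $(x,z)$, the point $z$ lies in the interior of $S_x$.*

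*Proof.* We show that $z_0\in\operatorname{int}S_{x_0}$ almost surely.

**The case $\chi>0$.** By (4.1), the series $\sum_s\Delta_{s-1}/\Delta_s^2$ converges. Lemma 3.1 then gives $\rho>0$ such that every $f^s_{x_{-s}}$ has an inverse branch $\phi^{(s)}$ on $B(z_0,\rho)$ along the backward orbit.

At level $k$ take
$$s=\Big\lceil\Big(r+2+\frac1{100}\Big)\frac{k\log b}\chi\Big\rceil,\qquad\text{so that}\qquad\Delta_sR=\theta^{-2}e^{o(k)}.$$
Let $\zeta\in B(z_0,\rho/2)$. For large $k$ we have $\phi^{(s)}(\zeta)\in B(z_{-s},R)$. By Lemma 4.1, some point of $S_{x_{-s}}$ lies within $\theta^4R$ of $\phi^{(s)}(\zeta)$. By Lemma 3.1, its image under $f^s_{x_{-s}}$ lies within
$$4\theta^4R\Delta_s=\theta^2e^{o(k)}$$
of $\zeta$. This image belongs to the closed set $S_{x_0}$. Letting $k\to\infty$ gives $\zeta\in S_{x_0}$.

**The case $\chi=0$.** Here no expansion is available to magnify a single scale, and we use infinitely many scales in succession. Define
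$$k_1=k_0,\qquad k_{i+1}=\Big\lceil\Big(1+\frac1{200(r+2)}\Big)k_i\Big\rceil,\qquad s_1=0,\qquad s_{i+1}=s_i+Hk_i.$$
Write $R_i$, $\theta_i$, $N_i$ for the quantities at level $k_i$. Then $s_i=O(k_i)$ and
$$b^{-(r+2)}\theta_iR_i\le R_{i+1}\le\theta_iR_i,\qquad b^{-N_i}\le R_{i+1}^2.\tag{4.2}$$
By Lemma 4.1, the segment from time $-s_{i+1}$ to time $-s_i$ is flexible for large $i$. Its total derivative is $D_i=\Delta_{s_{i+1}}/\Delta_{s_i}=e^{o(k_i)}$. Put
$$e_i=\sup\big\{\operatorname{dist}(\zeta,S_y):\ y\in[0,1],\ |y-x_{-s_i}|\le R_i^2,\ \zeta\in B(z_{-s_i},R_i)\big\}.$$
Since $z_{-s_i}\in S_{x_{-s_i}}$ and $S_y$ is Lipschitz in $y$, we have $e_i\le2R_i$ for large $i$. We claim that, for large $i$,
$$e_i\le192\,D_i\,e_{i+1}.\tag{4.3}$$

Take $(y,\zeta)$ as in the definition of $e_i$, and let $\gamma=\gamma_{-s_{i+1}}$. Flexibility provides a word $w'$ for the target $\zeta$. All intermediate curves are $K$-Lipschitz, so $[\gamma,w',y]$ is $CR_i^2$-close to $[\gamma,w',x_{-s_i}]$. By Lemma 3.2, the segment $[\gamma,w',y]$ is $\frac1{16}$-good, and its total derivative $D$ satisfies
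$$\theta_i/16\le D\le48D_i.$$
It ends within $2\theta_i^4R_i$ of $\zeta$.

Let $\phi$ be the inverse branch along this whole segment, defined on the disc of radius $\theta_i^3$ about its endpoint. Put $y'=h_{w'}(y)$ and $\zeta'=\phi(\zeta)$. The first $N_i$ digits of $w'$ are those of $x_{-s_{i+1}}$. So (4.2) gives $|y'-x_{-s_{i+1}}|\le R_{i+1}^2$, and also
$$\operatorname{dist}(\zeta',z_{-s_{i+1}})\le\operatorname{dist}(\zeta',\gamma(y'))+KR_{i+1}^2\le64\,\theta_i^3R_i+KR_{i+1}^2<R_{i+1}.$$
Thus $(y',\zeta')$ is admissible in the definition of $e_{i+1}$. Hence some $\zeta''\in S_{y'}$ lies within $e_{i+1}$ of $\zeta'$.

Since $4De_{i+1}\le e^{o(k_i)}R_i=o(\theta_i^3)$, Lemma 3.1 shows that the image of $\zeta''$ under $f^{Hk_i}_{y'}$ lies within $4De_{i+1}$ of $\zeta$. By (2.1) this image belongs to $S_y$. This proves (4.3).

Iterating (4.3), we get for large $i$ and all $j>i$
$$e_i\le192^{\,j-i}\,\frac{\Delta_{s_j}}{\Delta_{s_i}}\,2R_j.$$
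We have $j=O(\log k_j)$ and $\Delta_{s_j}=e^{o(k_j)}$, while $R_j=b^{-(r+2)k_j}$. So the right side tends to $0$ as $j\to\infty$, and $e_i=0$. Therefore $B(z_{-s_i},R_i)\subset S_{x_{-s_i}}$. Rational maps are open, so (2.1) gives $z_0\in\operatorname{int}S_{x_0}$. ∎

The Schwarz lemma now leaves only the possibility of isometric motion inside the support. We exclude it by a convexity argument in the spirit of the invariance principle [Le].

**Proposition 4.3.** *We have $S_x=\widehat{\mathbb C}$ for every $x$.*

*Proof.* Suppose not. Then $S_x\ne\widehat{\mathbb C}$ for all $x$ in some interval. By (2.1) and the surjectivity of rational maps, the same holds for every $x$ whose orbit enters this interval. It therefore holds for almost every $x$.

For $\mu$-almost every $p=(x,z)$, let $U(p)$ be the component of $\operatorname{int}S_x$ containing $z$. It exists by Proposition 4.2, and it is a hyperbolic domain. We have $f_x(U(p))\subset U(Fp)$.

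*The maps are coverings.* Let $\varrho(p)$ be the density at $z$ of the hyperbolic metric of $U(p)$, relative to the spherical metric. By the Schwarz–Pick lemma,
$$g(p):=\log\varrho(p)-\log\varrho(Fp)-\log\|Df_x(z)\|\ge0.$$
By recurrence, $\log\varrho(F^np)$ is bounded along a subsequence for almost every $p$. The ergodic theorem then gives $\int g\,d\mu=-\chi$. Hence $\chi=0$ and $g=0$ almost everywhere. So $f_x\colon U(p)\to U(Fp)$ is a covering and a local isometry.

*The coverings are injective.* For $n\in\mathbb N$, let $a_n(p)$ be the hyperbolic area of the hyperbolic ball of radius $n$ about $z$ in $U(p)$. The map $f_x$ sends this ball onto the corresponding ball in $U(Fp)$. Therefore $a_n(Fp)\le a_n(p)$, with equality only if $f_x$ is injective on the ball. Recurrence forces equality almost everywhere.

Every component of $\operatorname{int}S_x$ has positive $\mu_x$-measure. Thus, for almost every $x$, the map $f_x$ sends each component isometrically onto a component of $\operatorname{int}S_{Tx}$.

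*The fibre measures are equivariant.* For a component $U$ of $\operatorname{int}S_x$, let $d_U$ and $dA_U$ be its hyperbolic distance and area. Define
$$G_{x,U}(z)=\frac1{\mu_x(U)}\int_U\big(1-d_U(z,z')\big)_+\,d\mu_x(z'),\qquad\mathcal Q(x,U)=\int_UG_{x,U}^2\,dA_U.$$
The function $G_{x,U}$ is continuous and at most $1$. It is positive, because $U\subset\operatorname{supp}\mu_x$. It tends to $0$ at $\partial U$, because $d_U$ is complete and $\mu_x$ is finite. Also, $\mathcal Q(x,U)$ is at most the area of a ball of radius $1$ in the hyperbolic plane.

For almost every $y$ and each component $V$ of $\operatorname{int}S_y$, formula (2.1) gives the convex combination
$$G_{y,V}=\sum\frac{\mu_x(U)}{b\,\mu_y(V)}\,G_{x,U}\circ(f_x|_U)^{-1}.$$
The sum is over the pairs $(x,U)$ with $Tx=y$ and $f_x(U)=V$. By convexity,
$$\mu_y(V)\,\mathcal Q(y,V)\le\frac1b\sum\mu_x(U)\,\mathcal Q(x,U).$$
Sum over $V$ and integrate over $y$. Both sides then become the finite number $\int\mathcal Q(x,U(p))\,d\mu(p)$. So equality holds almost everywhere. By strict convexity of the squared $L^2$ norm, $G_{y,V}\circ f_x=G_{x,U}$ for every pair in the sum.

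It follows that the function $p=(x,z)\mapsto G_{x,U(p)}(z)$ is $F$-invariant. By ergodicity it equals a positive constant almost everywhere. Since $U\subset\operatorname{supp}\mu_x$, the continuous function $G_{x,U}$ equals this constant on all of $U$, for almost every $x$. This contradicts the fact that it tends to $0$ at $\partial U$. ∎

**Theorem 4.4.** *A flexible system is regular or chaotic. In the polynomial case it is regular.*

*Proof.* Suppose that the system is not regular. By ergodic decomposition, some ergodic Gibbs u-state $\mu$ has $\chi(\mu)\ge0$. By Proposition 4.3 it has full support. By Lemma 2.3, every ergodic Gibbs u-state has non-negative exponent. Each of them then has full support, again by Proposition 4.3. These two properties pass to averages, so the system is chaotic.

In the polynomial case, $\mu$ would give positive measure to the forward invariant set $\mathbb T\times\mathcal N$. By ergodicity this set would have full measure. Then (3.1) would give $\chi(\mu)\le-\log b$, a contradiction. ∎

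## 5 Families and generic systems

**Theorem 5.1.** *Main Result 3 holds.*

*Proof.* Combine Proposition 3.4 and Theorem 4.4. ∎

Corollary 1.5 is a special case. Indeed $|t|\le1/4$, so the constant term has modulus at most $2$, and every system there is dominated.

**Theorem 5.2.** *Main Result 2 holds.*

*Proof.* Let $\mathcal R$ be the set of regular $C^1$ systems. For a non-empty open set $O\subset\mathbb T\times\widehat{\mathbb C}$, let $\mathcal G_O$ be the set of dominated $C^1$ systems all of whose Gibbs u-states give positive measure to $O$.

We first show that both sets are open in the $C^1$ topology. Let $f^{(n)}\to f$ in $C^1$, with $f$ dominated. A single space $\Gamma_K$ serves for $f$ and for all $f^{(n)}$ with $n$ large. Let $\nu_n$ be stationary for $f^{(n)}$. Any limit point $\nu$ of $(\nu_n)$ is stationary for $f$.

- If $\chi(\mu_{\nu_n})\ge0$ for all $n$, then $\int\varphi\,d\mu_\nu\ge0$ for every $\delta>0$. Hence $\chi(\mu_\nu)\ge0$.
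- If $\mu_{\nu_n}(O)=0$ for all $n$, then $\mu_\nu(O)=0$.

So $\mathcal R$ and $\mathcal G_O$ are open.

Let $r<\infty$, and let $f$ be a dominated $C^r$ system. Apply Theorem 5.1 with $\Lambda$ a single point. As $k_0\to\infty$, the systems $f^t$ tend to $f$ in $C^r$. Hence $\mathcal R\cup\mathcal G_O$ is $C^r$-dense among dominated systems, and in the polynomial case so is $\mathcal R$. These sets are $C^1$-open, and smooth systems are dense in each $C^r$. So the same statements hold for $r=\infty$. This proves the polynomial case.

In the rational case, let $O$ run through a countable base. The intersection of the sets $\mathcal R\cup\mathcal G_O$ is residual. If a system in this intersection is not regular, then all its Gibbs u-states have full support, and some ergodic one has non-negative exponent. By Lemma 2.3 the system is chaotic. ∎
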